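\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
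\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}

\title[On the structure of Jacquet modules]{On the structure of Jacquet modules of irreducible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50 (primary), 22E35, 20C08 (secondary)}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field, and let $P=MU$ be a parabolic subgroup. The centre of $M$ acts on the Jacquet module of an irreducible representation of $G$, in general not semisimply. We prove that the monodromy filtration of this action is canonical and that its graded pieces are semisimple representations of $M$. In particular, the Jacquet module is semisimple if and only if no logarithms appear in the asymptotics of matrix coefficients along $P$. For symplectic and odd orthogonal groups we determine the filtration for discrete series of segment type, and we give a recursion which computes it on the minimal Jacquet modules of tempered representations.
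\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-archimedean local field and let $G$ be the group of $F$-points of a connected reductive group. All representations will be smooth and complex. For a parabolic subgroup $P=MU$ we write $r_P(\pi)$ for the normalized Jacquet module of $\pi$. If $\pi$ is irreducible, this is a representation of $M$ of finite length. Its quotients describe the embeddings of $\pi$ into induced representations, and the action of the centre of $M$ describes the asymptotics of the matrix coefficients of $\pi$.

The Jacquet modules of an essentially square integrable representation $\delta([\rho,\nu^k\rho])$ of a general linear group are irreducible or zero (\cite{Z}). In that case a formula in the Grothendieck group tells the whole story. Mati\'c and Tadi\'c \cite{MT} found the corresponding formula for the representations of segment type of classical groups. Some constituents appear in it twice, and the formula cannot say whether the two copies form a direct sum or are joined by a Jordan block of the centre. The number of embeddings and the presence of logarithms in the matrix coefficients both depend on the answer. The same limitation applies to the structure formula of Tadi\'c \cite{T} and to the algorithm of Atobe \cite{At} for all tempered representations of these groups, since they compute semisimplifications.

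In this paper we study the Jacquet module itself, for every $G$, every $P$ and every irreducible $\pi$. We show that its failure to be semisimple is controlled by a single central element of $M$. The logarithm of the unipotent part of this element defines a filtration, and the graded pieces of this filtration are semisimple. Nothing of this kind holds for a general representation of $M$ of finite length, because there are many non-split extensions on which the centre acts by scalars.

Several earlier results are related to ours. For general linear groups, when one block of $M$ carries a cuspidal representation, the socle of the Jacquet module and the largest Jordan block are known from work of Grojnowski--Vazirani and Kleshchev (\cite{GV}, \cite{K}). Reeder \cite{Re} related minimal Jacquet modules of Iwahori-spherical representations to the cohomology of subvarieties of flag varieties. For real groups the Jacquet functor is a nearby cycle functor (\cite{ENV}), and our theorem resembles Gabber's theorem on the monodromy filtration of nearby cycles. Hard Lefschetz theorems have recently been applied to Jantzen filtrations of induced modules in \cite{FH}, \cite{Ci} and \cite{Dr}. We do not know of a statement of our theorem in the literature even for $GL(n,F)$, although for that group the geometric tools have long been available.

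The proof passes to graded Hecke algebras by a theorem of Solleveld \cite{So}. We describe restriction to a parabolic subalgebra by induction of perverse sheaves, in the manner of Lusztig \cite{L}. The central element then becomes a relatively ample class, and the relative hard Lefschetz theorem applies. To treat every $G$ we need sheaves for Hecke algebras with arbitrary parameters. For this we use the reducibility of the adjoint representation in characteristic two. This idea is due to Antor \cite{An}, and it extends the exotic geometry of Kato \cite{Ka}.

The paper is arranged as follows. Section 2 fixes notation and states the results that we quote. Section 3 constructs the sheaves, and Section 4 contains the main theorem and its corollaries. In the last three sections we turn to classical groups. There we refine the structure formula, describe the Jacquet modules of discrete series of segment type, and treat top Jacquet modules of tempered representations.

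We close the introduction with the main statements. Let $A_M$ be the maximal split torus in the centre of $M$. We call $a\in A_M$ \emph{contracting} if $|\beta(a)|_F<1$ for every root $\beta$ of $A_M$ in $U$. Let $N_a$ be the logarithm of the unipotent part of $a$ acting on $r_P(\pi)$.

\medskip
\noindent\textbf{Theorem.} \emph{Let $\pi$ be an irreducible representation of $G$. There is a unique finite increasing filtration $(\cW_i)_{i\in\Z}$ of $r_P(\pi)$ by subrepresentations such that, for every contracting $a$,
$$
N_a\cW_i\subseteq \cW_{i-2}\quad(i\in\Z),\qquad N_a^i\colon \gr_ir_P(\pi)\xrightarrow{\ \sim\ }\gr_{-i}r_P(\pi)\quad(i\geq0).
$$
Every $\gr_ir_P(\pi)=\cW_i/\cW_{i-1}$ is a semisimple representation of $M$. These filtrations are compatible with the transitivity of Jacquet modules.}
\medskip

We call $\cW$ the \emph{weight filtration}, and we say that the constituents of $\gr_i$ have weight $i$. For a discrete series of segment type and a maximal parabolic subgroup, the constituents of multiplicity one in the formula of \cite{MT} have weight $0$. Each constituent of multiplicity two has the weights $1$ and $-1$, so its two copies are always joined by a Jordan block (Theorem \ref{segment}). For tempered representations, Theorem \ref{top} computes the weights of the minimal Jacquet module and of the Jacquet module of $GL$-type. We do not determine the extension classes between the graded pieces.

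\section{Notation}

A representation $X$ of $M$ of finite length is the direct sum of its generalized eigenspaces $X_\chi$ for $A_M$. On $X_\chi$ we put $N_a=\log(\chi(a)^{-1}X(a))$. This is a nilpotent endomorphism of $X$.

A nilpotent endomorphism $N$ of an object of an abelian category determines a unique finite increasing filtration $\cW$ such that $N\cW_i\subseteq\cW_{i-2}$ and $N^i\colon\gr_i\to\gr_{-i}$ is an isomorphism for $i\ge0$ (\cite[1.6.1]{D2}). It is called the monodromy filtration. By uniqueness, it is preserved by exact functors and is compatible with $N$-stable direct sum decompositions. For a statement $\mathsf S$, the symbol $[\mathsf S]$ is $1$ if $\mathsf S$ holds and $0$ otherwise.

We recall graded Hecke algebras. Let $\ft^*_\Q$ be a finite dimensional rational vector space. Let $\ft^*$ be its complexification, $\ft$ the dual space, and $S=\C[\ft]$. Let $R\subset\ft^*_\Q$ be a reduced root system, not necessarily spanning, with positive roots $R^+$ and Weyl group $W$. Let $k\colon R\to\C^\times$ be $W$-invariant. The algebra $\HH^\circ=S\otimes\C[W]$ has $S$ and $\C[W]$ as subalgebras, and
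$$
s_\beta f=s_\beta(f)s_\beta+k_\beta\,\frac{f-s_\beta(f)}{\beta}\qquad(f\in S,\ \beta\text{ simple}).
$$
A set $J$ of simple roots determines $R_J$, $W_J$ and the subalgebra $\HH_J=S\otimes\C[W_J]$. If a finite group $\Gamma$ acts on $\ft^*_\Q$ preserving these data, and $\natural$ is a $2$-cocycle of $\Gamma$, one forms the crossed product $\HH=\HH^\circ\rtimes\C[\Gamma,\natural]$. The generalized eigenvalues $\mu\in\ft$ of $S$ on a finite dimensional module will be called its exponents.

Let $Q$ be a parabolic subgroup of $G$ with Levi factor $L$, and let $\xi$ be an irreducible unitary cuspidal representation of $L$. Let $L^1$ be the subgroup generated by the compact subgroups of $L$, and put $\ft^*_\Q=(L/L^1)\otimes\Q$. We write $x_l$ for the image of $l\in L$ in $\ft^*_\Q$. A real $\mu\in\ft$ defines the character $\chi_\mu(l)=e^{x_l(\mu)}$. For $P=MU$ with $P\supseteq Q$ and $M\supseteq L$, let $\mathcal C_M$ be the category of representations of $M$ of finite length whose irreducible subquotients have cuspidal support of the form $(L,\xi\chi_\mu)$ with $\mu$ real.

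\begin{theorem}[Solleveld]\label{sol}
There are an algebra $\HH=\HH_G$ as above, subalgebras $\HH_M=\HH_J\rtimes\C[\Gamma_M,\natural]$, and equivalences between $\mathcal C_M$ and the category of finite dimensional $\HH_M$-modules with real exponents, with the following properties.
\begin{enumerate}
\item The group $W\rtimes\Gamma$ is the stabilizer of $\xi$ in $N_G(L)/L$. The elements of $R$ are multiples of the coroots of $(G,A_L)$ whose Harish-Chandra $\mu$-function vanishes at $\xi$, and the poles of that function among the $\xi\chi_\mu$ are given by $\beta(\mu)=\pm k_\beta$. The positive system is determined by $Q$, and $R_J$ consists of the elements belonging to $M$.
\item The functor $r_P$, followed by the projection to $\mathcal C_M$, corresponds to restriction from $\HH$ to $\HH_M$.
\item The action of $a\in A_M$ corresponds to the action of $\omega_\xi(a)\exp(x_a)$, where $\omega_\xi$ is the central character. The representation $\xi\chi_\mu$ corresponds to the character $\mu$ of $\HH_L=S$.
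\end{enumerate}
\end{theorem}

This is \cite[Theorem B]{So}, applied to the parabolic subgroup opposite to $Q$ and written for left modules. Property (3) is contained in the construction. The module attached to $X$ is a sum of generalized eigenspaces of $\C[L/L^1]$ in $\Hom_M(\Pi,X)$, where $\Pi$ is induced from $\xi\otimes\C[L/L^1]$. The element $x_l$ acts by the logarithm of $l$, and $a$ acts on $\Pi$ as $\omega_\xi(a)a\in\C[L/L^1]$.

All varieties below are over $\overline{\mathbb F}_2$, whatever $F$ is. Sheaves have coefficients in $\overline\Q_\ell$ with $\ell$ odd. We identify this field with $\C$ and omit Tate twists. We call a perverse sheaf pure if it is a direct summand of one coming from a pure perverse sheaf over a finite field.

\begin{lemma}\label{lef}
Let $f\colon X\to Y$ be projective and let $K$ be a pure perverse sheaf on $X$. Then the $\pH^j(f_*K)$ are pure and semisimple. If $\eta_1,\dots,\eta_i$ are Chern classes of $f$-ample line bundles, then $\eta_1\cdots\eta_i\colon \pH^{-i}(f_*K)\to\pH^i(f_*K)$ is an isomorphism.
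\end{lemma}

\begin{proof}
When all the $\eta_j$ are equal, this is \cite[5.1.14, 5.3.8, 5.4.4, 5.4.10]{BBD}. The general case follows by induction on $i$. Let $i\ge2$. Working locally on $Y$, embed $X$ in $\mathbb P\times Y$ by a multiple of $\eta_1$. Make the smooth base change to $\mathbb P^\vee\times Y$, and let $h\colon X'\to\mathbb P^\vee\times Y$ be the universal hyperplane section. It is smooth over $X$, so a shift $K'$ of the pullback of $K$ is pure and perverse. By the weak Lefschetz theorem (\cite[5.4.11]{BBD}) and its dual, restriction and the Gysin map identify the base change of $\pH^{\mp i}(f_*K)$ with $\pH^{\mp(i-1)}(h_*K')$. Under these identifications $\eta_1\cdots\eta_i$ becomes a non-zero multiple of $\eta_2\cdots\eta_i$.
\end{proof}

\section{Graded Hecke algebras and sheaves in characteristic two}

Fix a $W$-orbit $\cO\subset\ft$. Let $\widehat\HH$ and $\widehat S=\bigoplus_{\mu\in\cO}\widehat S_\mu$ be the completions of $\HH^\circ$ and $S$ at the corresponding maximal ideal of the centre $S^W$. Let $1_\mu$ be the unit of $\widehat S_\mu$. The algebra $\HH^\circ$ acts on $S=\HH^\circ\otimes_{\C[W]}\C$, with
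\begin{equation}\label{pol}
(s_\beta-1)\cdot f=\frac{k_\beta-\beta}{\beta}\,\big(f-s_\beta(f)\big).
\end{equation}
The map $\HH^\circ\to\End_{S^W}(S)$ becomes an isomorphism over the fraction field of $S^W$. So the action is faithful, and so is the action of $\widehat\HH$ on $\widehat S$. For a simple root $\beta$ we define $\psi_{\beta,\mu}\colon\widehat S_\mu\to\widehat S_{s_\beta\mu}$ by
$$
\psi_{\beta,\mu}(f)=\begin{cases}(f-s_\beta(f))/\beta&\text{if }\beta(\mu)=0,\\ (\beta-k_\beta)\,s_\beta(f)&\text{if }\beta(\mu)=-k_\beta,\\ s_\beta(f)&\text{otherwise.}\end{cases}
$$
By \eqref{pol}, this operator differs from $1_{s_\beta\mu}(s_\beta-1)1_\mu$ by a unit of $\widehat S_{s_\beta\mu}$, and $\widehat\HH$ is generated by $\widehat S$ and the $\psi_{\beta,\mu}$. For $y\in W$ we choose a reduced expression, and we let $\psi_{y,\mu}\colon\widehat S_\mu\to\widehat S_{y\mu}$ be the corresponding product. Put
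\begin{equation}\label{deg}
d_\beta(\mu)=[\beta(\mu)=k_\beta]+[\beta(\mu)=-k_\beta]-2[\beta(\mu)=0],\qquad d(y,\mu)=\sum_{\beta>0,\ y\beta<0}d_\beta(\mu).
\end{equation}

Now choose $\lambda\in\cO$, and put
$$
R_\lambda=\{\beta\in R:\beta(\lambda)=0\},\qquad \Phi=\{\beta\in R:\beta(\lambda)=k_\beta\}.
$$
These sets are disjoint. The Weyl group $W_\lambda$ of $R_\lambda$ is the stabilizer of $\lambda$.

\begin{lemma}\label{pair}
There are a split connected reductive group $\bG$ over $\mathbb F_2$, with maximal torus $\bT$, and a representation $V$ of $\bG$, with the following properties. We have $X^*(\bT)\otimes\Q=\ft^*_\Q$, the root system of $\bG$ is $R_\lambda$, and its Weyl group is $W_\lambda$. Furthermore, $V=\bigoplus_{\gamma\in\Phi}V_\gamma$, where $V_\gamma$ is a line on which $\bT$ acts by a positive rational multiple of $\gamma$.
\end{lemma}

\begin{proof}
Taking products, we may assume that $R$ is irreducible and spans $\ft^*$. Suppose first that $R$ is not of type $G_2$. Let $\bG$ be the Levi subgroup with roots $R_\lambda$ in the simply connected Chevalley group of type $R$. For $c\neq0$, the span $\mathfrak g(c)$ of the root vectors $e_\gamma$ with $\gamma(\lambda)=c$ is $\bG$-stable. If $R$ is simply laced, we take $V=\mathfrak g(k)$.

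If there are two root lengths, the subspace $\mathfrak g_s(c)$ spanned by short root vectors is also $\bG$-stable. Indeed, suppose that $\gamma$ is short and $\gamma+i\beta$ is a long root, with $\beta\in R$ and $i\geq1$. Then $i=1$, the root $\beta$ is short and orthogonal to $\gamma$, and $\gamma-\beta$ is a root. By Chevalley's formula the root element $u_\beta(t)$ sends $e_\gamma$ to $e_\gamma\pm2te_{\gamma+\beta}=e_\gamma$. If $k_s$ and $k_l$ are the values of $k$ on short and long roots, we take
$$
V=\mathfrak g_s(k_s)\oplus\mathfrak g(k_l)/\mathfrak g_s(k_l).
$$

Let $R$ be of type $G_2$. If $R_\lambda=R$ then $V=0$, and if $R_\lambda=\emptyset$ then $\bG$ is a torus. Otherwise $R_\lambda=\{\pm\beta\}$, and we take $\bG=SL_2\times\mathbb G_m$ with a sufficiently fine character lattice for $\mathbb G_m$. A root $\gamma\in\Phi$ orthogonal to $\beta$ is a character of $\bG$. Any other orbit $\{\gamma,s_\beta\gamma\}\subseteq\Phi$, divided by $|\langle\gamma,\beta^\vee\rangle|$, is the set of weights of a twist of the standard representation of $SL_2$.
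\end{proof}

Let $(\bG,V)$ be any pair with these properties. Let $\bB$ be the Borel subgroup with roots $R_\lambda^+=R_\lambda\cap R^+$, and put $\cX=\{w\in W:wR^+\supseteq R^+_\lambda\}$. The map $w\mapsto w^{-1}\lambda$ is a bijection from $\cX$ to $\cO$. For $w\in\cX$ put $V_w=\bigoplus_{\gamma\in\Phi\cap wR^+}V_\gamma$. This is the sum of the positive weight spaces of a $\bB$-dominant cocharacter, so it is $\bB$-stable. Let $\cL_w$ be the direct image of the constant perverse sheaf under the projective map $\widetilde V_w=\bG\times_\bB V_w\to V$. In the $\bG$-equivariant derived category of $V$, put
$$
\cL=\bigoplus_{w\in\cX}\cL_w,\qquad A=\Ext^*_\bG(\cL,\cL).
$$
The graded algebra $A$ acts on $H^*_\bG(V,\cL)=\bigoplus_{w\in\cX}S$. We identify the summand indexed by $w$ with the polynomials in $\widehat S_\mu$, where $\mu=w^{-1}\lambda$, so that $x-x(\mu)\in\widehat S_\mu$ corresponds to $wx$ for $x\in\ft^*$.

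The next proof follows the method of \cite{VV} and \cite{Sa}. In type $A$, the comparison with the Hecke algebra is that of \cite{BK} and \cite{Ro}.

\begin{proposition}\label{ext}
The action of $A$ is faithful. It identifies $A$ with the subalgebra of $\widehat\HH$ generated by the elements $1_\mu$, $(x-x(\mu))1_\mu$ and $\psi_{\beta,\mu}$, and these have degrees $0$, $2$ and $d_\beta(\mu)$. The elements $\psi_{y,\mu}$, $y\in W$, form a basis of $A1_\mu$ as a right $S1_\mu$-module.
\end{proposition}

\begin{proof}
The algebra $A$ is the equivariant Borel--Moore homology of the varieties $Z_{w',w}=\widetilde V_{w'}\times_V\widetilde V_w$, with the convolution product and the convolution action. This is \cite[8.6]{CG}, whose proof uses only the six operations. The diagonal gives the idempotents and the multiplications by polynomials.

Let $\beta$ be simple, $\mu=w^{-1}\lambda$ and $\gamma=w\beta$. If $\gamma\in R_\lambda$, then $\gamma$ is simple in $R_\lambda^+$ and $V_w$ is stable under the minimal parabolic subgroup $\bP_\gamma$. Push-forward and pull-back along $\widetilde V_w\to\bG\times_{\bP_\gamma}V_w$ give the operator $\pm(1-s_\gamma)/\gamma$, which is $\pm\psi_{\beta,\mu}$. If $\gamma\notin R_\lambda$, then $w'=ws_\beta\in\cX$. The correspondence $\bG\times_\bB(V_w\cap V_{w'})$ acts as multiplication by the Euler class of $V_{w'}/(V_w\cap V_{w'})$. This class is a non-zero multiple of $\gamma$ if $-\gamma\in\Phi$, that is, if $\beta(\mu)=-k_\beta$. Otherwise it is $1$. So the operator is a non-zero multiple of $\psi_{\beta,\mu}$. Its degree is $2[-\gamma\in\Phi]-\dim V_{w'}+\dim V_w=d_\beta(\mu)$.

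For $z\in W_\lambda$, the part $Z^z$ of $Z_{w',w}$ lying over the $\bG$-orbit of $(\bB,z\bB)$ is a vector bundle over that orbit, with fibre $V_{w'}\cap zV_w$. Hence the homology of $Z_{w',w}$ is a free $S$-module on the classes $[\overline{Z^z}]$. By localization at the $\bT$-fixed points, $[\overline{Z^z}]$ acts as $c_z\,z+\sum_{z'<z}c_{z,z'}\,z'$ with rational functions as coefficients. Up to a non-zero constant,
$$
c_z=\prod_{\gamma\in\Phi\cap I}\gamma\ \Big/\prod_{\gamma\in R_\lambda\cap I}\gamma,\qquad I=w'R^+\setminus zwR^+.
$$
The automorphisms $z$ are linearly independent over the field of rational functions, so the action is faithful.

The map $(w',z)\mapsto y=w'^{-1}zw$ is a bijection from $\cX\times W_\lambda$ to $W$. The factors of $\psi_{y,\mu}$ correspond to the elements of $I$. They are multiplication operators and divided differences, and the number of divided differences is $|R_\lambda\cap I|$, the length of $z$ in $W_\lambda$. Expanding the product, we get a non-zero multiple of $c_z\,z$ and terms with shorter elements of $W_\lambda$. Thus $\psi_{y,\mu}$ is a non-zero multiple of $[\overline{Z^z}]$ modulo the $S$-span of the classes of shorter elements. The remaining claims follow by induction on the length.
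\end{proof}

In particular, the graded subalgebra $A\subset\widehat\HH$ does not depend on $\lambda$ or on $(\bG,V)$, and $\widehat\HH$ is its completion. A finite dimensional $\HH^\circ$-module with exponents in $\cO$ is the same as a finite dimensional $A$-module killed by all elements of sufficiently large degree. We shall consider only such $A$-modules.

By Lemma \ref{lef} and Deligne's splitting criterion \cite{D1}, the complex $\cL$ is the direct sum of its shifted perverse cohomology sheaves in the equivariant category. These are semisimple there, because $\bG$ is connected. Thus
\begin{equation}\label{dec}
\cL\cong\bigoplus_\cF E_\cF\otimes\cF,\qquad A\cong\bigoplus_{\cF,\cF'}\ \bigoplus_{n\geq0}\Hom(E_\cF,E_{\cF'})\otimes\Ext^n_\bG(\cF,\cF'),
\end{equation}
where $\cF$ runs over the simple perverse sheaves which occur, and $E_\cF=\bigoplus_j\Hom(\cF,\pH^j\cL)$. The terms with $n=0$ form the semisimple subalgebra $\bigoplus\End(E_\cF)$. The terms with $n>0$ form an ideal whose high powers lie in large degrees. Therefore the $E_\cF$ are precisely the simple modules.

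A grading of a simple module is unique up to a shift. We call it \emph{normalized} if the pieces of degrees $j$ and $-j$ have the same dimension for all $j$. By Lemma \ref{lef}, the grading of $E_\cF$ is normalized.

Over the semisimple subalgebra, any graded $A$-module decomposes as $X=\bigoplus E_\cF\otimes X_\cF$, with graded vector spaces $X_\cF$. Put
\begin{equation}\label{can}
X^{(j)}=\bigoplus_\cF E_\cF\otimes X_\cF^{\geq j}.
\end{equation}
The next statement is immediate from \eqref{dec}.

\begin{corollary}\label{filt}
Each $X^{(j)}$ is a graded submodule, and $X\mapsto X^{(j)}$ is an exact functor. The quotient $X^{(j)}/X^{(j+1)}$ is a direct sum of normalized simple modules with degrees raised by $j$.
\end{corollary}

Finally, let $A$ denote for a moment the product of the algebras attached to the $W$-orbits in one orbit of $W\rtimes\Gamma$. The group $\Gamma$ permutes the generators in Proposition \ref{ext} and preserves their degrees. So $A\rtimes\C[\Gamma,\natural]$ is graded, with $\Gamma$ in degree zero. A simple $\HH$-module is a simple module over a finite dimensional graded quotient of this algebra, and hence admits a grading. Its restriction to $A$ is a sum of $\Gamma$-conjugates of one graded simple module. After a shift, all these summands are normalized, and we again call this grading normalized.

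\section{The weight filtration of Jacquet modules}

\begin{theorem}\label{main}
Let $\pi$ be an irreducible representation of $G$ and let $P=MU$ be a parabolic subgroup. Then
\begin{enumerate}
\item[$(A1)$] The monodromy filtration $\cW$ of $N_a$ on $r_P(\pi)$ is the same for all contracting $a$. For any contracting $a_1,\dots,a_i$, the product $N_{a_1}\cdots N_{a_i}$ induces an isomorphism $\gr_ir_P(\pi)\to\gr_{-i}r_P(\pi)$.
\item[$(A2)$] Every $\gr_ir_P(\pi)$ is a semisimple representation of $M$.
\item[$(A3)$] Let $P'\subseteq P$ be a parabolic subgroup. The filtration of $r_{P'}(\pi)$ induces on the subquotient $r_{P'\cap M}(\gr_ir_P(\pi))$ its own weight filtration, shifted by $i$. Consequently,
$$
\gr_nr_{P'}(\pi)\cong\bigoplus_{i+j=n}\gr_j\,r_{P'\cap M}\big(\gr_ir_P(\pi)\big).
$$
\item[$(A4)$] All weights with which a given irreducible representation occurs in $r_P(\pi)$ have the same parity.
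\end{enumerate}
\end{theorem}

\begin{proof}
The Jacquet module decomposes according to cuspidal support. So it is enough to treat its projection to $\mathcal C_M$ for each choice of $(Q,L,\xi)$, and we apply Theorem \ref{sol}. Then $\pi$ becomes a simple $\HH$-module and $N_a$ becomes the nilpotent part of $x_a$. The element $x_a\in\ft^*_\Q$ is fixed by $W_J$. The numbers $\langle x_a,\beta^\vee\rangle$, for $\beta\in R^+\setminus R_J$ and contracting $a$, are non-zero and all have the same sign.

A simple $\HH$-module is semisimple over $\HH^\circ$. An $\HH_M$-module which is semisimple over $\HH_J$ is semisimple, by averaging over $\Gamma_M$. Also, the monodromy filtration depends only on the linear operator $N_a$. For $(A1)$--$(A3)$ we may therefore replace $\pi$ by a simple $\HH^\circ$-module $E$, and $r_P$ by restriction to $\HH_J$.

This restriction is a direct sum over the $W_J$-orbits of exponents. Fix one of them, and choose the point $\lambda$ of Section 3 in it. Let $e$ be the sum of the $1_\mu$ for $\mu\in W_J\lambda$. These $\mu$ correspond to the elements of $\cX\cap W_J$. We write $E=E_\cF$, and we have to study $eE$.

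Choose a cocharacter of $\bT$ which vanishes on $R_J$ and is positive on $R^+\setminus R_J$. It defines a parabolic subgroup $\bP\supseteq\bB$ with Levi factor $\bM$, the space $V^0$ of fixed vectors, and the sum $V^{\geq0}$ of its non-negative weight spaces. The pair $(\bM,V^0)$ has the properties of Lemma \ref{pair} for $R_J$ and $\lambda$. Let $\cL^J=\bigoplus_\cG E_\cG\otimes\cG$ and $A_J$ be its complex and its algebra.

Consider the projective map
$$
b\colon Y=\bG\times_\bP V^{\geq0}\longrightarrow V.
$$
An $\bM$-equivariant complex $K$ on $V^0$ pulls back to a $\bP$-equivariant complex on $V^{\geq0}$, which is the same as a $\bG$-equivariant complex on $Y$. Let $K_Y$ be its shift by $\dim Y-\dim V^0$, and put $\Ind K=b_*K_Y$. The functor $K\mapsto K_Y$ is exact for the perverse $t$-structures.

For $w\in\cX\cap W_J$, the space $V_w$ is the preimage of $V^0_w$ in $V^{\geq0}$. By base change, $(\cL^J_w)_Y$ is the direct image of the constant perverse sheaf under the projective map $\widetilde V_w\to Y$. It follows that every $\cG_Y$ is pure, and that $\Ind\cL^J_w=\cL_w$. Thus $\Ind$ defines a homomorphism $A_J\to eAe$. Up to a shift we have $H^*_\bG(V,\Ind K)=H^*_\bM(V^0,K)$, naturally in $K$. So this homomorphism is compatible with the faithful actions of the two algebras on polynomials. By Proposition \ref{ext}, it is the inclusion induced by $\HH_J\subseteq\HH^\circ$.

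We now have
$$
eE=\bigoplus_n\Hom(\cF,\pH^n\Ind\cL^J)=\bigoplus_\cG E_\cG\otimes X_\cG,\qquad X^j_\cG=\Hom\big(\cF,\pH^j(b_*\cG_Y)\big),
$$
and this is the decomposition used in \eqref{can} for the graded $A_J$-module $eE$.

The nilpotent part of $x_a$ is $\sum_{\mu\in W_J\lambda}(x_a-x_a(\mu))1_\mu$. Since $x_a$ is $W_J$-invariant, this element of $A_J$ is the action of $x_a\in H^2_\bM(\mathrm{pt})$ on $\cL^J$. It therefore acts on $E_\cG\otimes X_\cG$ through the second factor, by the cup product with the image of $x_a$ in $H^2(Y)$. A non-zero multiple of $x_a$ is a character of $\bP$ defining an ample line bundle on $\bG/\bP$, by the sign condition above. Since $Y$ is closed in $\bG/\bP\times V$, the pullback of this bundle is $b$-ample. Lemma \ref{lef} now shows that
$$
N_{a_1}\cdots N_{a_i}\colon X^{-i}_\cG\longrightarrow X^i_\cG
$$
is an isomorphism. Hence $\cW_i=(eE)^{(-i)}$ is the monodromy filtration of $N_a$ for every contracting $a$. This proves $(A1)$, and Corollary \ref{filt} gives $(A2)$.

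For $(A3)$ we take $Q\subseteq P'$, and $P'$ gives a subset $J'\subseteq J$. By Proposition \ref{ext}, the inclusions $A_{J'}\subseteq A_J\subseteq A$ preserve degrees. The filtration \eqref{can} for $A_{J'}$ is an exact functor on graded modules. So the filtration of $E$ induces on $(eE)^{(-i)}/(eE)^{(-i+1)}$ the filtration \eqref{can} of this subquotient. The subquotient is a sum of normalized simple $A_J$-modules with degrees lowered by $i$. Applying what we have proved to these simple modules, we get the first claim of $(A3)$. The second follows from it and $(A2)$.

For $(A4)$, let $p(\mu)$ be the number of $\beta\in R^+$ with $\beta(\mu)=k_\beta$. For simple $\beta$ we have $d_\beta(\mu)\equiv p(s_\beta\mu)-p(\mu)$ modulo $2$. So for a normalized simple module $E$ there is $\varepsilon(E)\in\Z/2\Z$ such that
\begin{equation}\label{par}
1_\mu E^j\neq0\quad\Longrightarrow\quad j\equiv p(\mu)+\varepsilon(E)\pmod2.
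\end{equation}
The function $p$ is $\Gamma$-invariant, so $\varepsilon$ has the same value on all simple summands of a simple $\HH$-module. The same holds for $\HH_M$. The contribution of $R^+\setminus R_J$ to $p$ is constant on orbits of $W_J\rtimes\Gamma_M$. Comparing \eqref{par} for $E$ and for $E_\cG$, we obtain $(A4)$.
\end{proof}

\begin{corollary}\label{semis}
Let $X\neq0$ be a direct summand of $r_P(\pi)$, and let $l$ be its largest weight.
\begin{enumerate}
\item $X$ is semisimple if and only if one contracting element acts semisimply on it. This happens if and only if $l=0$.
\item The Loewy length of $X$ lies between $l+1$ and $2l+1$.
\item A constituent of multiplicity $m$ in $X$ has only weights $i$ with $|i|\leq m-1$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $N_a^l\neq0$ and $N_a^{l+1}=0$ on $X$. The operator $N_a$ maps every subrepresentation into its radical, which gives the lower bound in (2). The upper bound follows from $(A2)$, and (1) follows from (2). A constituent of weight $i$ also has the weights $|i|,|i|-2,\dots,-|i|$, which gives (3).
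\end{proof}

Let $\delta_P$ be the modulus character. By \cite[Section 4]{Ca}, for a contracting $a$ and large $n$, a matrix coefficient of $\pi$ has the expansion
$$
\langle\pi(a^n)u,\tilde u\rangle=\delta_P^{1/2}(a)^n\sum_\chi\chi(a)^n\,\langle\exp(nN_a)u_\chi,\tilde u\rangle_P.
$$
Here $u_\chi$ is the image of $u$ in $r_P(\pi)_\chi$, and $\langle\ ,\tilde u\rangle_P$ runs over all smooth linear forms on $r_P(\pi)$. The last factor is a polynomial in $n$. Its non-constant terms are the logarithmic terms of the expansion. Thus we obtain the following.

\begin{corollary}
The largest degree of the polynomial attached to $\chi$, over all matrix coefficients, is the largest weight of $r_P(\pi)_\chi$. It does not depend on the contracting element $a$. The Jacquet module $r_P(\pi)$ is semisimple if and only if, for one contracting $a$, no matrix coefficient has logarithmic terms.
\end{corollary}

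\begin{corollary}
Let $\pi$ be an irreducible representation of $GL(n,F)$, and let $\pi^{(m)}$, $0<m<n$, be a Bernstein--Zelevinsky derivative. The monodromy filtration of $\pi^{(m)}$ defined by a uniformizer in the centre of $GL(n-m,F)$ has semisimple graded pieces.
\end{corollary}

\begin{proof}
The derivative is obtained from the Jacquet module for $GL(n-m,F)\times GL(m,F)$ by taking Whittaker coinvariants in the second factor. This functor is exact, and it sends an irreducible representation to an irreducible one or to zero. A uniformizer in the first factor is contracting.
\end{proof}

\section{Weights for classical groups}

From now on $F$ has characteristic zero, and $G_n$ is the symplectic group or the split odd special orthogonal group of rank $n$. We use the notation $\nu=|\det|_F$, $\times$, $\rtimes$, $m^*$ and $\mu^*$ of \cite{MT}. Fix an irreducible self-dual cuspidal representation $\rho$ of a general linear group and an irreducible cuspidal representation $\sigma$ of a classical group. Let $\alpha\in\frac12\Z_{\geq0}$ be such that $\nu^\alpha\rho\rtimes\sigma$ reduces. We abbreviate $\delta([\nu^x\rho,\nu^y\rho])$ to $\delta[x,y]$.

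We consider subquotients of $\nu^{a_1}\rho\times\dots\times\nu^{a_n}\rho\rtimes\sigma$ with all $a_i\in\alpha+\Z$. The representation $\nu^{a_1}\rho\otimes\dots\otimes\nu^{a_n}\rho\otimes\sigma$ will be written as the word $(a_1,\dots,a_n)$. For irreducible $\pi$, with minimal non-zero standard Jacquet module $r_{\min}(\pi)$, put
$$
\ch\pi=\sum_iv^i\,\gr_ir_{\min}(\pi).
$$
This is a linear combination of words with coefficients in $\Z[v,v^{-1}]$, invariant under $v\mapsto v^{-1}$. A Jordan block of size $m$ of a contracting element contributes $v^{m-1}+v^{m-3}+\dots+v^{1-m}$.

We apply Theorem \ref{sol} to $\xi=\rho\otimes\dots\otimes\rho\otimes\sigma$ (compare \cite{H}). Words are then exponents, and $W\rtimes\Gamma$ is the Weyl group of type $B_n$. If $\alpha>0$, then $R$ is of type $B_n$. If $\alpha=0$, then $R$ is of type $D_n$ and $|\Gamma|=2$. In both cases \eqref{deg} may be computed with the roots of $B_n$, taking $k=1$ on $e_i\pm e_j$ and $k=\alpha$ on $e_i$. The proof of Theorem \ref{main}, for $J=\emptyset$, shows that $\ch\pi$ is the graded character of the normalized simple module attached to $\pi$.

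For words $\ba$ and $\bb$ of lengths $m$ and $n$, put
$$
\ba\rtimes\bb=\sum_wv^{d(w,\ba\bb)}\,w(\ba\bb),
$$
where $w$ runs over the minimal representatives of $W(B_{m+n})/(S_m\times W(B_n))$. We extend this linearly in $\bb$. The longest representative $w_1$ sends $\ba\bb$ to $\ba^\vee\bb$, where $\ba^\vee=(-a_m,\dots,-a_1)$. The number $d(w_1,\ba\bb)$ is the same for all words $\bb$ of a given $\pi$, and we denote it by $D(\ba,\pi)$. The following lemma refines the structure formula of \cite{T} on the level of minimal Jacquet modules.

\begin{lemma}\label{str}
Let $\delta=\delta[x,y]$ and $\ba=(y,y-1,\dots,x)$. Let $\pi$ be irreducible, and let $\pi_1,\dots,\pi_r$ be the composition factors of $\delta\rtimes\pi$. There are integers $c_j$ such that
$$
\ba\rtimes\ch\pi=\sum_jv^{c_j}\ch\pi_j.
$$
Suppose that $x=-y$. If $r=1$, then $c_1=D(\ba,\pi)/2$. If $\pi$ is unitary and $D(\ba,\pi)=0$, then we can take all $c_j=0$.
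\end{lemma}

\begin{proof}
Give the $\HH_M$-module of $\delta\otimes\pi$ its normalized grading. Its graded character is the concatenation $\ba\,\ch\pi$. We induce it to $\HH$, using the graded algebras of Section 3. Choose the reduced expressions in Proposition \ref{ext} compatibly with the coset decomposition. Then the basis given there shows that the induced graded module has character $\ba\rtimes\ch\pi$. This induction is left adjoint to restriction. So it corresponds to induction from the opposite parabolic subgroup, which has the composition factors $\pi_j$. A graded composition series gives the first claim.

If $x=-y$, then $w_1$ fixes $\ba\bb$. The map $w\mapsto ww_1$ permutes the representatives, and $d(w,\ba\bb)+d(ww_1,\ba\bb)=D(\ba,\pi)$. So the mean degree of the induced module is $D(\ba,\pi)/2$. This number is therefore an average of the $c_j$ with positive coefficients, which settles the case $r=1$.

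If $\pi$ is unitary, the induced module is semisimple, and every $\pi_j$, with degrees raised by $c_j$, is a graded quotient of it. By adjunction, the Jacquet module of $\pi_j$ has an irreducible subrepresentation of weight $c_j$. It is killed by $N_a$, so $c_j\leq0$. If the average is zero, all the $c_j$ vanish.
\end{proof}

\begin{remark}
If a constituent of weight $i$ is counted with the coefficient $v^i$, one obtains deformations $m^*_v$ and $\mu^*_v$ of $m^*$ and $\mu^*$. By $(A3)$, they satisfy $(1\otimes\mu^*_v)\mu^*_v=(m^*_v\otimes1)\mu^*_v$. When several representations $\rho$ occur in the cuspidal support, $\HH^\circ$ is a tensor product of algebras of the above kind and the weights add. This is why we work with one $\rho$.
\end{remark}

\section{Representations of segment type}

Let $\alpha\leq c<d$ with $c,d\in\alpha+\Z$. Then $\delta[-c,d]\rtimes\sigma$ has two square integrable subrepresentations $\delta_\pm(c,d)$. More generally, for $x+y\geq0$ we use the decomposition
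$$
\delta[-x,y]\rtimes\sigma=\delta_+(x,y)+\delta_-(x,y)+L_\alpha(x,y)
$$
from the introduction of \cite{MT}. The terms are denoted there by $\delta([\nu^{-x}\rho,\nu^y\rho]_\pm;\sigma)$ and $L_\alpha(\delta([\nu^{-x}\rho,\nu^y\rho]);\sigma)$. Each term is irreducible or zero and is symmetric in $x$ and $y$, and the non-zero terms are distinct. Put $\Delta(x,y)=\delta[x+1,c]\times\delta[y+1,d]$. The main formula of \cite{MT} reads
\begin{equation}\label{mt}
\begin{split}
\mu^*(\delta_\pm(c,d))={}&\sum_{\substack{x\leq c,\ y\leq d\\x+y\geq0}}\Delta(x,y)\otimes\delta_\pm(x,y)+\sum_{\substack{y<x\leq c\\x+y\geq0}}\Delta(x,y)\otimes L_\alpha(x,y)\\
&+\sum_{y=-c-1}^{\pm\alpha-1}\Delta(-y-1,y)\otimes\sigma.
\end{split}
\end{equation}
The cuspidal support of $\Delta(x,y)$ determines the unordered pair $\{x,y\}$. So the Jacquet modules of $\delta_\pm(c,d)$ for the maximal parabolic subgroups are direct sums of components $X_{x,y}$ with $x\leq y$.

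For $x<y\leq c$, the representation $\tau_{x,y}=\Delta(y,x)$ is irreducible, and $\Delta(x,y)=\tau_{x,y}+\tau'_{x,y}$, where $\tau'_{x,y}$ is the irreducible subrepresentation of $\Delta(x,y)$.

\begin{theorem}\label{segment}
The components of the Jacquet modules of $\delta_\pm(c,d)$ are as follows.
\begin{enumerate}
\item[$(B1)$] If $x<y\leq c$, $x+y\geq0$ and $\delta_\pm(x,y)\neq0$, then $X_{x,y}$ has three non-zero graded pieces:
\begin{align*}
\gr_{1}\cong\gr_{-1}&\cong\tau_{x,y}\otimes\delta_\pm(x,y),\\
\gr_0&\cong\big(\tau'_{x,y}\otimes\delta_\pm(x,y)\big)\oplus\big(\tau_{x,y}\otimes L_\alpha(x,y)\big).
\end{align*}
\item[$(B2)$] If the sign is $+$, $0\leq y\leq\alpha-1$ and $x=-y-1$, then $X_{x,y}$ has three non-zero graded pieces: $\gr_1\cong\gr_{-1}\cong\tau_{x,y}\otimes\sigma$ and $\gr_0\cong\tau'_{x,y}\otimes\sigma$.
\item[$(B3)$] All other components are irreducible or zero.
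\end{enumerate}
In particular, the centre of the Levi subgroup does not act semisimply on any of the components in $(B1)$ and $(B2)$.
\end{theorem}

\begin{proof}
Collecting the terms of \eqref{mt} indexed by $(x,y)$ and $(y,x)$, we get $(B3)$ and the composition factors listed in $(B1)$ and $(B2)$. In these two cases write $\pi'$ for $\delta_\pm(x,y)$ and $\sigma$ respectively. The constituent $\tau_{x,y}\otimes\pi'$ has multiplicity two and the others have multiplicity one. By Corollary \ref{semis}(3), the others have weight $0$, and it remains to show that a weight $i$ of $\tau_{x,y}\otimes\pi'$ is odd.

Consider the words
\begin{align*}
\ba'&=(c,\dots,x+1)(d,\dots,c+1)(c,\dots,y+1),\\
\ba&=(d,\dots,c+1)(c,\dots,x+1)(c,\dots,y+1).
\end{align*}
Each occurs exactly once among the shuffles of $(c,\dots,x+1)$ and $(d,\dots,y+1)$. For $\ba'$ one sees this from the position of the letter $d$, and for $\ba$ from the position of the letter $x+1$. By Frobenius reciprocity, $\ba'$ occurs in $\tau'_{x,y}$ and $\ba$ occurs in $\tau_{x,y}$. They have multiplicity one there, and hence weight $0$.

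Let $\bb$ occur in $\pi'$ with weight $j$. By $(A3)$, the word $\ba'\bb$ occurs in $\delta_\pm(c,d)$ with weight $j$, and $\ba\bb$ occurs with weight $i+j$. Interchanging two adjacent letters changes the parity of the function $p$ in \eqref{par} exactly when they differ by $1$. In passing from $\ba'$ to $\ba$ this happens once, for the letters $c$ and $c+1$. So $i$ is odd by \eqref{par}.
\end{proof}

\section{Top Jacquet modules of tempered representations}

Let $T$ be an irreducible tempered representation of the kind considered in Section 5, with parameter $(\phi,\epsilon)$ in the classification of Arthur \cite{Ar}. For $x\geq0$ in $\alpha+\Z$, let $m_x=m_x(T)$ be the multiplicity of $\rho\otimes S_{2x+1}$ in $\phi$. If $m_x>0$, let $\epsilon(x)$ be the sign of this summand. We put $m_{-1/2}=0$ and $\epsilon(-1/2)=1$. For $\sigma$ itself, $m_y=1$ if $0\leq y\leq\alpha-1$, and $m_y=0$ otherwise. If $\bb$ is a word of $T$, then we have the equality of multisets (see \cite{X})
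\begin{equation}\label{supp}
\sum_ym_y(T)\,[-y,y]=\bb+\bb^\vee+\sum_ym_y(\sigma)\,[-y,y].
\end{equation}

If $m_x\geq2$, let $T^0_x$ be the tempered representation obtained by removing two copies of $\rho\otimes S_{2x+1}$ and restricting $\epsilon$. If $x>0$ and $m_x\geq1$, replace one copy of $\rho\otimes S_{2x+1}$ by $\rho\otimes S_{2x-1}$. Let $T^+_x$ be the tempered representation with this parameter in which the summands indexed by $x$ and $x-1$ have the sign $\epsilon(x)$, the other signs being unchanged. If $m_x=2$, define $T^-_x$ in the same way with the sign $-\epsilon(x)$. We take $T^\pm_x=0$ if $\epsilon(x-1)$ was already defined and differs from $\pm\epsilon(x)$.

Write $\nu^x\rho\otimes\mathrm{Jac}_xT$ for the part of $\mu^*(T)$ with first factor $\nu^x\rho$. The following facts are in \cite[Sections 4 and 5]{At}; see in particular Theorem 4.2 there.
\begin{enumerate}
\item[(a)] If $m_x\geq3$, then $T=\delta[-x,x]\rtimes T^0_x$.
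\item[(b)] $\mathrm{Jac}_xT=0$ if $x<0$, if $m_x=0$, or if $x=0$ and $m_0=1$. If $m_0=2$, then $\mathrm{Jac}_0T=T^0_0$. If $x>0$ and $m_x=1$, then $\mathrm{Jac}_xT=T^+_x$.
\item[(c)] Let $x>0$ and $m_x=2$, and let $\Lambda$ be the Langlands quotient of $\delta[-x+1,x]\rtimes T^0_x$. In the Grothendieck group,
$$
\delta[-x+1,x]\rtimes T^0_x=\Lambda+T^+_x+T^-_x,\qquad \mathrm{Jac}_xT=\Lambda+2T^+_x.
$$
\end{enumerate}

\begin{lemma}\label{D}
For $z\geq-1/2$ and $x>0$ we have
$$
D((z,\dots,-z),T)=-2m_z,\qquad D((x,\dots,-x+1),T)=1-m_{x-1}-m_x.
$$
\end{lemma}

\begin{proof}
Put $g_y(a)=[a=y]+[a=-y]$ and $\langle a,b\rangle=[|a-b|=1]-2[a=b]$, and extend both additively to multisets. In $D(\ba,T)$, the roots $e_i\pm e_j$ involving one letter of $\ba$ and one of $\bb$ contribute $\langle\ba,\bb+\bb^\vee\rangle$. Since $\langle a,-a\rangle=(g_{1/2}-g_0)(a)$, the roots $e_i+e_j$ involving two letters of $\ba$ contribute $\frac12\langle\ba,\ba^\vee\rangle-\frac12(g_{1/2}-g_0)(\ba)$. The roots $e_i$ contribute $(g_\alpha-g_0)(\ba)$.

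We have $\langle a,[-y,y]\rangle=(g_{y+1}-g_y)(a)$. Its sum over $0\leq y\leq\alpha-1$ is $(g_\alpha-g_0-g_{1/2})(a)$. Thus \eqref{supp} gives
$$
D(\ba,T)=\sum_ym_y\langle\ba,[-y,y]\rangle+\tfrac12\langle\ba,\ba^\vee\rangle+\tfrac12(g_0+g_{1/2})(\ba).
$$
Both formulas now follow from
\[
\langle[s,t],[s',t']\rangle=[t+1=s']+[t'+1=s]-[s=s']-[t=t'].\qedhere
\]
\end{proof}

Let $\partial_x$ be the linear map which deletes the first letter of a word if that letter is $x$, and kills all other words. If $T$ is not cuspidal, then $\ch T=\sum_x(x)\,\partial_x\ch T$. So the next theorem computes $\ch T$ by induction on the rank. At $v=1$ it becomes the recursion of Atobe.

\begin{theorem}\label{top}
Let $T$ be as above.
\begin{enumerate}
\item[$(C1)$] If $m_x\geq3$ for some $x$, then $\ch T=v^{m_x-2}\,(x,\dots,-x)\rtimes\ch T^0_x$.
\item[$(C2)$] In the cases listed in {\rm(b)}, $\partial_x\ch T=\ch\mathrm{Jac}_xT$.
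\item[$(C3)$] If $x>0$ and $m_x=2$, then $\nu^x\rho\otimes\Lambda$ has weight $0$, and $\nu^x\rho\otimes T^+_x$ has the weights $1$ and $-1$ if it is non-zero. Furthermore,
$$
\partial_x\ch T=v^{m_{x-1}-1}\,(x,\dots,-x+1)\rtimes\ch T^0_x+v\ch T^+_x-v^{-1}\ch T^-_x.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Claim $(C1)$ follows from (a) and Lemmas \ref{str} and \ref{D}. Claim $(C2)$ follows from $(A3)$, since an irreducible component has weight $0$.

We prove $(C3)$. The constituent $\nu^x\rho\otimes\Lambda$ has multiplicity one, and so has weight $0$. By (b), $\mathrm{Jac}_xT^\pm_x$ is irreducible whenever $T^\pm_x\neq0$. So if $T^+_x\neq0$, a Jacquet module of $T$ has a constituent with first factor $\nu^x\rho\times\nu^x\rho$. The Jacquet module of this irreducible representation is a non-split self-extension of $\nu^x\rho\otimes\nu^x\rho$, by Frobenius reciprocity. By Corollary \ref{semis}(1), the centre of the first factor does not act semisimply on it. Hence $N_a\neq0$ on the component $\nu^x\rho\otimes\mathrm{Jac}_xT$, and the two copies of $\nu^x\rho\otimes T^+_x$ have weights $\pm1$. By $(A3)$,
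\begin{equation}\label{one}
\partial_x\ch T=\ch\Lambda+(v+v^{-1})\ch T^+_x.
\end{equation}

Put $\ba=(x,\dots,-x+1)$, $\ba_0=(x-1,\dots,-x+1)$ and $m=m_{x-1}$. By Lemma \ref{str} and (c),
\begin{equation}\label{two}
\ba\rtimes\ch T^0_x=v^{c}\ch\Lambda+v^{c_+}\ch T^+_x+v^{c_-}\ch T^-_x.
\end{equation}
The first $2x$ letters of a word on the left-hand side are a shuffle of initial pieces of $\ba$, of $\ba^\vee$ and of a word of $T^0_x$. All such pieces except $\ba^\vee$ itself have a non-negative sum, by Casselman's criterion for $T^0_x$. Thus the words beginning with $\ba^\vee$ come only from $w_1$. They belong to $\Lambda$, whose Jacquet module contains $\delta[-x,x-1]\otimes T^0_x$ exactly once, and hence with weight $0$. Therefore $c=D(\ba,T^0_x)=1-m$.

Since $\mathrm{Jac}_xT^0_x=0$, we have
$$
\mathrm{Jac}_x(\delta[-x+1,x]\rtimes T^0_x)=\delta[-x+1,x-1]\rtimes T^0_x=\mathrm{Jac}_xT^+_x+\mathrm{Jac}_xT^-_x.
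$$
The last equality is the decomposition of tempered induction according to the possible signs of $\rho\otimes S_{2x-1}$. So $\mathrm{Jac}_x\Lambda=0$. Now restrict the graded induced module which gave \eqref{two} to the part with first letter $x$. By the basis in Proposition \ref{ext}, this part is the graded module induced from $\delta[-x+1,x-1]\otimes T^0_x$. Its graded composition factors are the $\mathrm{Jac}_xT^\pm_x$, with degrees raised by $c_\pm$. If only one of them is non-zero, its shift is $D(\ba_0,T^0_x)/2=-m$, by Lemmas \ref{str} and \ref{D}. If both are non-zero, then $m=0$, and the last paragraph of the proof of Lemma \ref{str} shows that both shifts are $0$. In either case \eqref{two} becomes
$$
v^{m-1}\,\ba\rtimes\ch T^0_x=\ch\Lambda+v^{-1}(\ch T^+_x+\ch T^-_x).
$$
Substituting this into \eqref{one} completes the proof.
\end{proof}

For example, for $\alpha=1/2$ the recursion gives
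$$
\ch\delta_+(\tfrac12,\tfrac32)=(v+v^{-1})(\tfrac32,\tfrac12,\tfrac12)+(\tfrac12,\tfrac32,\tfrac12)+(\tfrac32,\tfrac12,-\tfrac12),
$$
in agreement with $(B1)$ for $x=-1/2$ and $y=1/2$.

\begin{remark}
The semisimplified minimal Jacquet modules of the irreducible representations of a general linear group are linearly independent. Hence their weighted versions are linearly independent over $\Z[v,v^{-1}]$. By $(A3)$, Theorem \ref{top} therefore also determines, up to isomorphism, every graded piece of the Jacquet module of $GL$-type of $T$.
\end{remark}

\end{document}
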